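\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\X}{\mathbb X}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\sD}{\mathsf D}
\newcommand{\sW}{\mathsf W}
\newcommand{\sN}{\mathsf N}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Critical Anisotropy for Order in Random Field $O(n)$ Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the classical $O(n)$ model, $n\ge2$, in a symmetric random field of
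strength $\eps$. For isotropic fields it has no magnetic order in dimension
$d\le4$. We prove that this conclusion fails for generic field distributions:
for $d\ge3$ the model orders at small $\eps$ and low temperature whenever the
smallest eigenvalue of the field covariance is simple. In three dimensions we
determine, up to a power of $|\log\eps|$, how much anisotropy makes the
magnetization large. It is $\eps^4$ if placed in the Hamiltonian and $\eps^2$ if
placed in the covariance, as predicted by Berzin, Morosov and Sigov.
\end{abstract}
\maketitle

\section{Introduction}

We ask how much anisotropy a magnet with continuous spins needs in order to stay
ordered in a weak random field. Each site $x\in\Z^d$ carries a spin $\sigma_x$ in
the unit sphere $\bS\subset\R^n$, $n\ge2$, and a random vector $h_x\in\R^n$. The
$h_x$ are i.i.d., have covariance matrix $\Sigma$ with eigenvalues
$\lambda_1\le\dots\le\lambda_n$, and satisfy
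\begin{equation}\label{E:law}
h_0\overset{d}{=}-h_0,\qquad \E\exp(|h_0|^2/K^2)\le2
\end{equation}
for a constant $K$. Given a symmetric matrix $\sD$ and a finite set
$\Lambda\subset\Z^d$, put
\begin{equation}\label{E:Ham}
H_\Lambda(\sigma;h)=\frac12\sum_{\langle xy\rangle\cap\Lambda\ne\varnothing}
|\sigma_x-\sigma_y|^2+\sum_{x\in\Lambda}\sigma_x\cdot\sD\sigma_x
-\eps\sum_{x\in\Lambda}h_x\cdot\sigma_x ,
\end{equation}
the spins outside $\Lambda$ being prescribed. The Gibbs measure is
$\mu_\Lambda=Z_\Lambda(h)^{-1}e^{-\beta H_\Lambda}\prod_{x\in\Lambda}d\nu(\sigma_x)$,
where $\nu$ is the uniform probability measure on $\bS$. We write
$\langle\cdot\rangle_\Lambda$ for its expectation.

To measure order along a unit vector $v$, add the term $-b\sum_xv\cdot\sigma_x$
to \eqref{E:Ham} and let $\Pi(b)$ be the limit of
$(\beta|\Lambda|)^{-1}\E\log Z_\Lambda$ along cubes. This pressure does not depend
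on the boundary condition, and it is convex and even in $b$. The spontaneous
magnetization $m^*(v)\in[0,1]$ is its right derivative at $b=0$. Three related
situations are understood.

\begin{itemize}
\item \textbf{Isotropic Fields.} Let $\sD=0$ and let $h_0$ be standard Gaussian.
Imry and Ma \cite{IM} predicted, and Aizenman and Wehr \cite{AW} proved, that
$m^*=0$ for $d\le4$, all $\beta$ and all $\eps>0$. Dario, Harel and Peled
\cite{DHP} gave rates. In dimensions three and four these proofs rely on the
rotation invariance of the law. For $d\le2$ the conclusion holds for every
non-degenerate Gaussian field \cite{AW}.

\item \textbf{Ising Spins.} For $n=1$ and $d\ge3$, order survives a weak field.
This is due to Imbrie \cite{Imb} and to Bricmont and Kupiainen \cite{BK}. Ding and
Zhuang \cite{DZ} found a short proof in which the spins and the field are flipped
together inside a contour.

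\item \textbf{Fields Along One Axis.} Let $n=2$ and let the field always be
vertical. Crawford \cite{Cr} proved that the spins order horizontally when $d=3$,
and Crawford and Ruszel \cite{CR} did so for $d=2$. Here the field has no
component in the direction of order. The two phases are therefore exchanged by an
exact symmetry of every sample.
\end{itemize}

None of these covers the generic case, in which $\Sigma$ is positive definite but
is not a multiple of the identity. Berzin, Morosov and Sigov \cite{BMS1,BMS2}
predicted that the Imry--Ma conclusion can then fail. Second order perturbation
theory \cite[eq.~(18)]{BMS2} suggests that the system feels the effective
anisotropy
\begin{equation}\label{E:W}
\sW=\sD+\tfrac12G(0)\,\eps^2\,\Sigma ,
\end{equation}
where $G$ is the Green function of the lattice Laplacian. Order should appear
once $\sW$ has an easy axis whose strength exceeds a critical value. For $d=3$
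the value predicted by Morosov and Sigov is of order $\eps^4$; see \cite{MS} and
\cite[eqs.~(41), (42)]{BMS2}. Volovik \cite{Vo} uses an analogous criterion for
superfluid $^3$He-A in deformed aerogel. We know of no earlier proof of these
predictions, even for one fixed positive definite $\Sigma$.

\subsection{Main Results}
Write $L=|\log\eps|$. Let $w_1\le\dots\le w_n$ be the eigenvalues of $\sW$ and let
$\kappa=w_2-w_1$.

\begin{theorem}\label{T:order}
Fix $d\ge3$, $n\ge2$ and $K\ge1$. There are $a,C<\infty$ and $\eps_0>0$ with the
following property. Suppose that \eqref{E:law} holds, that $0<\eps<\eps_0$, and
that
\[
\eps^4L^a\le\kappa\le\eps,\qquad w_n-w_1\le K\kappa,\qquad \beta\ge L^a/\kappa .
\]
If $v$ is a unit eigenvector of $\sW$ for $w_1$, then $m^*(v)\ge1-C/L$. Moreover,
there is almost surely more than one infinite volume Gibbs measure.
\end{theorem}

The exponent $4$ cannot be improved in three dimensions.

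\begin{theorem}\label{T:small}
Let $d=3$, let $h_0$ be Gaussian with $1\le\lambda_1\le\lambda_n\le K$, and let $v$
be a unit eigenvector of $\Sigma$ for $\lambda_1$. For all $\beta>0$ and
$\eps\in(0,1]$,
\[
m^*(v)\le C(n,K)\left(\frac{\|\sD\|+\eps^2(\lambda_2-\lambda_1)}{\eps^4}\right)^{1/9}.
\]
\end{theorem}

\begin{corollary}\label{C:main}
Let $\eps\to0$ with $\beta\ge\eps^{-4}$, and let $a$ be large enough.
\begin{enumerate}
\item Let $d\ge3$ and $\sD=0$. Fix a law satisfying \eqref{E:law} for which
$\lambda_1<\lambda_2$. Then $m^*(v)\to1$, where $v$ is the eigenvector for
$\lambda_1$.
\item Let $d=3$, $\sD=0$, and let $h_0$ be Gaussian with
$\Sigma=\mathrm{diag}(1,1+\delta,\dots,1+\delta)$. Then $m^*(e_1)\to1$ if
$\eps^2L^a\le\delta\le1$, and $m^*(e_1)\to0$ if $\delta/\eps^2\to0$.
\item Let $d=3$, let $h_0$ be standard Gaussian and $\sD=-\kappa e_1e_1^T$. Then
$m^*(e_1)\to1$ if $\eps^4L^a\le\kappa\le\eps$, and $m^*(e_1)\to0$ if
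$\kappa/\eps^4\to0$.
\item Let $d=3$, let $h_0$ be standard Gaussian and $\sD=0$. The magnetization
$\Pi'(b+)$ in a uniform field $b>0$ tends to $1$ if $b\ge\eps^4L^a$, and to $0$ if
$b/\eps^4\to0$.
\end{enumerate}
\end{corollary}

By (1), isotropy cannot be dropped from the Aizenman--Wehr theorem in dimensions
three and four. For Gaussian fields with generic covariance, the lower critical
dimension is two rather than four. Statement (4) expresses the Imry--Ma length
$\eps^{-2}$ of the isotropic model in thermodynamic terms.

\smallskip\noindent\textbf{Limitations.}
A logarithmic window separates the two theorems. Below the threshold we prove that
the magnetization is small, not that it vanishes. Our bound on the temperature
depends on $\eps$ and should be far from optimal. For $d\ge4$ we expect much less
anisotropy than $\eps^4$ to suffice.

\subsection{Heuristics and Plan of the Paper}
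Suppose that $-\Delta g=\eps h$. In continuum notation, with $P_u=\mathrm{Id}-uu^T$,
summation by parts turns the exchange and field energies into
\[
\tfrac12|\nabla\sigma|^2-\nabla g\cdot\nabla\sigma
=\tfrac12|\nabla\sigma-P_\sigma\nabla g|^2-\tfrac12|P_\sigma\nabla g|^2 .
\]
For fixed $\sigma$, the mean of the last term is the anisotropy in \eqref{E:W}, up
to a constant. The key idea of \cite{Cr} is to make this usable by a change of
variables. For $n=2$ it replaces the angle $\theta_x$ by
$\theta_x-g_x\cos\theta_x$. This absorbs the fast response to the field and leaves
a slow spin in a double well, to which a coarse-grained Peierls argument applies.
Our proof is built on that idea.

The substitution in \cite[\S8]{Cr} makes an error of order $\|g\|_\infty\eps^2$
per site. Our well may be only $\eps^4L^a$ deep, so we need a relative accuracy of
almost $\eps^2$. Two devices provide it.

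First, we split $g$ into dyadic pieces $g_k$ and compose one substitution per
scale, starting from the largest. For $d=3$ we have $|g_k|\sim\eps2^{k/2}$ and
$|\nabla g_k|\sim\eps2^{-k/2}$. Each scale then makes an error $\eps^2$ in
$\nabla\sigma-P_\sigma\nabla g$, and this error enters the energy squared.

Second, the fluctuating part of $|P_\sigma\nabla g|^2$ is itself a random
potential of size $\eps^2$. We sum it by parts and insert
$\nabla\sigma\approx P_\sigma\nabla g$ once more, in the spirit of controlled
rough paths \cite{Gu}. The resulting term is odd in $h$, so it averages out.

The block size is the width $\ell\sim\kappa^{-1/2}$ of a domain wall. All errors
are small compared with the energy $\ell^{d-2}$ of a wall crossing a block as soon
as $\eps\sqrt\ell$ is logarithmically small.

The remaining tools are borrowed. No symmetry of a single sample exchanges the
phases, so we flip the field with the spins as in \cite{DZ}. The price is bounded
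by the coarse-graining of Chalker \cite{Ch} and Fisher, Fr\"ohlich and Spencer
\cite{FFS}. Our surgery combines De Giorgi's choice of a good layer \cite{DG} with
the averaged projection of Hardt, Kinderlehrer and Lin \cite{HKL}. Rare bad
regions of the field are handled as in the theory of greedy lattice animals
\cite{CGGK}.

Section~\ref{S:prelim} defines the change of variables. Section~\ref{S:contours}
introduces contours and states what we need about the energy and the disorder.
Section~\ref{S:peierls} states the Peierls estimate and deduces
Theorem~\ref{T:order}. The surgery is in Section~\ref{S:surgery}, the energy
estimates are in Section~\ref{S:energy}, and the probabilistic estimates are in
Section~\ref{S:random}. Section~\ref{S:below} is independent of these and proves
Theorem~\ref{T:small} and the corollary.

\section{Preliminaries}\label{S:prelim}

Until Section~\ref{S:below} we assume the hypotheses of Theorem~\ref{T:order}. We
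rotate spin space so that $v=e_1$, and add a multiple of the identity to $\sD$ so
that $w_1=0$. Then $\|\sD\|\le C$. Let $\ell=2^J$ satisfy
$\ell\le\kappa^{-1/2}<2\ell$, and put $\gamma=\eps\sqrt\ell$. Thus
\begin{equation}\label{E:scales}
\tfrac12\eps^{-1/2}\le\ell\le\eps^{-2},\qquad J\le CL,\qquad
\eps\le\gamma\le L^{-a/4},\qquad \eps^2=\gamma^2/\ell .
\end{equation}

\smallskip\noindent\textbf{Convention on constants.}
The constants $C,c,C_0,C_1$, including those in exponents, depend only on $d,n,K$.
They do not depend on $a$. We choose $a$ large after all of them, and $\eps_0$
small after that. In particular any product $L^C\sqrt\gamma$ may be assumed small.
\smallskip

We write $\nabla_{xy}f=f_y-f_x$ and $\Delta f_x=\sum_{y\sim x}\nabla_{xy}f$. For an
edge $e=\langle x,x+\hat e_i\rangle$ we put $\nabla_ef=f_{x+\hat e_i}-f_x$. The
average of $f$ over a finite set $q$ is $[f]_q$, and $\langle x\rangle=1+|x|$.

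\subsection{Dyadic Cubes}
For each $k\ge0$ tile $\Z^d$ by the dyadic cubes of side $2^k$. Those of side
$\ell$ are called \emph{blocks}. The parent of a dyadic cube $q$ is $\hat q$.
Telescoping over scales gives, for a block $Q$,
\begin{equation}\label{E:Haar}
\sum_{x\in Q}F_xf_x=|Q|\,[F]_Q[f]_Q+\sum_{q\subsetneq Q}|q|\,[F]_q\,([f]_q-[f]_{\hat q}),
\end{equation}
where $q$ runs over dyadic cubes. Let $q$ have side $R$. Join each $y\in\hat q$ to
each $x\in q$ by changing the coordinates one after the other. An edge lies on at
most $(2R)^{d+1}$ of these paths. Hence
\begin{equation}\label{E:paths}
\frac1{|\hat q|}\sum_{x\in q,\,y\in\hat q}|f_x-f_y|\le2R\sum_{e\subset\hat q}|\nabla_ef|,
\qquad
|q|\,([f]_q-[f]_{\hat q})=\sum_{e\subset\hat q}\mathsf u^q_e\,\nabla_ef ,
\end{equation}
with coefficients $|\mathsf u^q_e|\le2R$ that do not depend on $f$. We set
$\mathsf u^q_e=0$ for $e\not\subset\hat q$.

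\subsection{The Corrector}
The Green function solves $-\Delta G=\mathbf 1_{\{0\}}$ and satisfies
$|G(x)|\le C\langle x\rangle^{2-d}$ and $|\nabla G(x)|\le C\langle x\rangle^{1-d}$
\cite[\S4.3]{LL}. Fix a smooth $\eta:\R^d\to[0,1]$ equal to $1$ for $|x|\le1/4$ and
to $0$ for $|x|\ge1/2$. Put $\eta_k=\eta(2^{-k}\cdot)$ for $k\ge0$ and
$\eta_{-1}=0$. For $0\le k\le J$ define
\[
G_k=(\eta_k-\eta_{k-1})G,\qquad \bar G=\sum_{k=0}^JG_k=\eta_JG,\qquad
\rho=\mathbf 1_{\{0\}}+\Delta\bar G .
\]
These kernels vanish for $|x|>\ell/2+1$, and $|\rho|\le C\ell^{-d}$. Since $d\ge3$,
\begin{equation}\label{E:kernels}
\|G_k\|_2\le C2^{k/2},\quad \|\nabla G_k\|_2\le C2^{-k/2},\quad
\|\rho\|_2\le C\ell^{-3/2},\quad |\nabla\bar G(x)|\le C\langle x\rangle^{1-d}.
\end{equation}
Set $g_k=\eps\,G_k*h$, $g=\sum_kg_k$, $r=\eps\,\rho*h$ and $B_{xy}=\nabla_{xy}g$. Then
\begin{equation}\label{E:Poisson}
\eps h=-\Delta g+r .
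\end{equation}
The matrices
$\mathsf M_x=\frac14\sum_{y\sim x}(B_{xy}B_{xy}^T-|B_{xy}|^2\,\mathrm{Id})$ have mean
$\chi(\Sigma-\tr\Sigma\,\mathrm{Id})$, where
\begin{equation}\label{E:chi}
\chi=\tfrac12\eps^2\sum_e(\nabla_e\bar G)^2=\tfrac12G(0)\eps^2+O(\gamma^2\ell^{-2}).
\end{equation}
Here we used $\sum_e(\nabla_eG)^2=G(0)$, and that edges at distance more than
$\ell/4-1$ from the origin contribute $O(1/\ell)$ to either sum. Let
$\sN_x=\mathsf M_x-\E\mathsf M_x$.

\subsection{The Change of Variables}
For $|\zeta|\le1/4$ and $u\in\bS$ let $T_\zeta u=(u+\zeta)/|u+\zeta|$. This is a
bijection of $\bS$. It and its inverse have Lipschitz constant at most
$1+C|\zeta|$, as one sees from the identity
\[
\left|\frac z{|z|}-\frac{z'}{|z'|}\right|^2=\frac{|z-z'|^2-(|z|-|z'|)^2}{|z||z'|}.
\]
Define
\[
\Phi_x^h=T_{g_{0,x}}\circ T_{g_{1,x}}\circ\dots\circ T_{g_{J,x}}
\quad\text{if }\sum_k|g_{k,x}|\le\sqrt\gamma,
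\]
and let $\Phi^h_x$ be the identity otherwise. We often omit the superscript. For
every $h$ and all $u,u'\in\bS$,
\begin{equation}\label{E:Phi}
|\Phi_xu-u|\le C\sqrt\gamma,\qquad
\tfrac12|u-u'|\le|\Phi_xu-\Phi_xu'|\le2|u-u'|,\qquad
\Phi^{-h}_x(-u)=-\Phi_x^hu .
\end{equation}
The \emph{slow spins} $\phi$ of a configuration $\sigma$ are defined by
$\sigma_x=\Phi_x\phi_x$.

\section{Block Energies, Contours, and Disorder Types}\label{S:contours}

\subsection{Block Energies}
Let $A_{xy}=\nabla_{xy}\sigma-P_{\sigma_x}B_{xy}$, and define
\begin{multline}\label{E:dens}
\mathfrak h_x(\sigma;h)=\frac14\sum_{y\sim x}\Big(|A_{xy}|^2
-\tfrac12(\nabla_{xy}\sigma\cdot B_{xy})|\nabla_{xy}\sigma|^2\Big)\\
+\sigma_x\cdot(\sD+\chi\Sigma+\sN_x)\sigma_x-r_x\cdot\sigma_x .
\end{multline}
Note that $\mathfrak h_x(-\sigma;-h)=\mathfrak h_x(\sigma;h)$. For a block $Q$ put
\[
\HH_Q(\sigma;h)=\sum_{x\in Q}\mathfrak h_x(\sigma;h),\qquad
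\KK_Q(\phi)=\sum_{x\in Q}\Big(\sum_{y\sim x}|\nabla_{xy}\phi|^2+\ell^{-2}|P_{e_1}\phi_x|^2\Big).
\]
The functional $\KK_Q$ contains no disorder. The next two statements are proved in
Section~\ref{S:energy}.

\begin{lemma}\label{L:identity}
If $\sigma=\sigma'$ and $h=h'$ outside $\Lambda$, then
\[
H_\Lambda(\sigma;h)-H_\Lambda(\sigma';h')=\sum_Q\big(\HH_Q(\sigma;h)-\HH_Q(\sigma';h')\big),
\]
and only finitely many terms are non-zero.
\end{lemma}

We identify blocks with the points of a second copy of $\Z^d$. Distances between
blocks are measured there, in the supremum norm. Two blocks are \emph{adjacent} if
they share a face, and connectedness refers to this relation.

\begin{proposition}[Normal Form]\label{P:normal}
There are random variables $X_Q(h)\ge0$ such that for all $h$ and all $\sigma$,
with slow spins $\phi$,
\begin{equation}\label{E:normal}
c\,\KK_Q(\phi)-X_Q\ell^{d-2}\le\HH_Q(\sigma;h)\le C\,\KK_Q(\phi)+X_Q\ell^{d-2}.
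\end{equation}
The variable $X_Q$ depends only on the field in blocks within distance $1$ of $Q$,
and its $L^{2d+1}(\bP)$ norm is at most $L^C\gamma$.
\end{proposition}

\subsection{Contours}
Let $\Lambda$ be a cube which is a union of blocks. We use the boundary condition
\[
\sigma_x=\Phi_xe_1,\quad\text{that is,}\quad\phi_x=e_1\qquad(x\notin\Lambda).
\]
Let $\Lambda^\circ$ consist of the blocks at distance at least $2$ from every block
outside $\Lambda$. The boundary condition does not depend on the field in
$\Lambda^\circ$.

A block is \emph{good} if $\KK_Q(\phi)\le\ell^{d-2}/L$, and \emph{bad} otherwise.
Its \emph{sign} $s_Q$ is $+1$ if $[\phi]_Q\cdot e_1\ge0$, and $-1$ otherwise. A
\emph{wall} is a pair of adjacent blocks with opposite signs.

\begin{lemma}\label{L:sign}
Every block satisfies $\sum_{x\in Q}|\phi_x-s_Qe_1|^2\le C\ell^2\KK_Q(\phi)$. Every
wall contains a bad block.
\end{lemma}

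\begin{proof}
Let $S$ be a block or the union of two adjacent blocks, and let $\KK_S$ be the
corresponding sum. The Poincar\'e inequality gives
$\sum_S|\phi_x-[\phi]_S|^2\le C\ell^2\KK_S$. Also
$\dist(\phi_x,\{\pm e_1\})^2\le2|P_{e_1}\phi_x|^2$. Hence
$|S|\dist([\phi]_S,\{\pm e_1\})^2\le C\ell^2\KK_S$, and so
$\sum_S|\phi_x-se_1|^2\le C\ell^2\KK_S$ for some sign $s$. For a single block, $s_Q$
is the best choice of $s$. For a wall the sum is at least $2\ell^d$, whichever
sign is used, so that $\KK_S\ge c\ell^{d-2}$.
\end{proof}

A \emph{contour} is a pair $\Gamma=(U,I)$ of sets of blocks with the following
properties. The set $U$ is finite, non-empty and connected, $I\subset\Lambda^\circ$,
and every edge of the edge boundary $\partial I$ has both ends in $U$. We write
$|U|$ for the number of blocks. Let $\tau=-1$ on $I$ and $\tau=+1$ elsewhere, viewed
also as a function of sites, and let $h^I=\tau h$. A finite connected set $U$ is
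\emph{anchored} if $\dist(0,U)\le|U|$.

We now attach contours to a configuration. Let $k_0=3\lceil L^3\rceil+4$. Link two
bad blocks if their distance is at most $2k_0$, and call the resulting classes
\emph{cores}. For a core $\Theta$, let $\Theta^j$ be the set of blocks within
distance $j$ of it.

By Lemma~\ref{L:sign}, each wall meets exactly one core. All the walls of a given
plaquette meet the same core. So the walls meeting $\Theta$ are even in number on
every plaquette, and they are therefore exactly the sign changes of a function
$s^\Theta$ on blocks. No wall lies outside $\Lambda$, and the complement of
$\Lambda$ is connected. We may thus require $s^\Theta=+1$ outside $\Lambda$. Then
$s=\prod_\Theta s^\Theta$. Define
\[
U=\Theta^{k_0},\qquad I=\{s^\Theta=-1\}\setminus\Theta^2 .
\]

\begin{lemma}\label{L:geom}
The pair $(U,I)$ is a contour, and all blocks of $U\setminus\Theta$ are good.
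Moreover:
\begin{enumerate}
\item If $Q\notin\Theta^3$, then $\tau$ is constant within distance $1$ of $Q$.
\item There is a sign $\varsigma$ such that $\tau_Qs_Q=\varsigma$ on
$U\setminus\Theta^2$. If $U\not\subset\Lambda$, then $\varsigma=+1$.
\item If the block at the origin is bad or has sign $-1$, then $U$ is anchored for
some core.
\end{enumerate}
\end{lemma}

\begin{proof}
By the definition of a core, $U$ is connected and meets no other core. If
$Q\notin\Theta^2$, then no block within distance $2$ of $Q$ lies in $\Theta$, so
$s^\Theta$ is constant on these blocks. This shows that $I\subset\Lambda^\circ$ and
that the edges of $\partial I$ lie in $\Theta^3$. It also gives (1), since
$\tau=s^\Theta$ outside $\Theta^2$.

The function $s\,s^\Theta$ changes sign only across walls that meet other cores. It
is therefore constant on $U$. It equals $+1$ outside $\Lambda$, which proves (2).

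If the origin is bad, take its core. If it has sign $-1$, choose $\Theta$ with
$s^\Theta_0=-1$. Both halves of the first coordinate axis then contain a wall
meeting $\Theta$, and hence a point of $U$. Since $U$ is connected, it is anchored.
\end{proof}

Let $\X(\Gamma)$ be the set of configurations having a core that produces $\Gamma$
in this way.

\subsection{Disorder}
Put $X_Q^*=\max_IX_Q(h^I)+\eps\,[\,|h|\,]_Q$, the maximum being over all sets of
blocks. Only the $2^{3^d}$ patterns near $Q$ matter, and each $h^I$ has the law of
$h$. So $X_Q^*$ has the locality and the moment bound stated for $X_Q$ in
Proposition~\ref{P:normal}. Call a contour \emph{regular} if
\begin{align}
\sum_{Q\in U}X_Q^*&\le L^{C_1}\gamma\,|U|,\label{E:R1}\\
\log Z_\Lambda(h^I)-\log Z_\Lambda(h)&\le\beta L^{C_1}\gamma\,\ell^{d-2}|U|.\label{E:R2}
\end{align}
The following two statements are proved in Section~\ref{S:random}.

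\begin{lemma}\label{L:count}
Let $1\le s\le N$. At most $(CN/s)^{ds}$ sets of $s$ blocks are contained in an
anchored set of at most $N$ blocks.
\end{lemma}

\begin{proposition}\label{P:regular}
One can choose $C_1$ so that, for every $\Lambda$ and $\beta$, with probability at
least $1-C/L$ all contours with anchored $U$ are regular.
\end{proposition}

\section{The Peierls Estimate and the Proof of Theorem~\ref{T:order}}\label{S:peierls}

Let $\theta=L^{-3d-2}\ell^{d-2}$.

\begin{lemma}[Peierls Estimate]\label{L:Peierls}
Every regular contour satisfies $\mu_\Lambda(\X(\Gamma))\le e^{-\beta\theta|U|/2}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:order}]
Let $Q$ be a block of $\Lambda$. After a translation it is the block at the origin.
By Lemma~\ref{L:count} there are at most $C^N$ anchored sets $U$ of $N$ blocks. Each
allows at most $2^{dN}$ sets $I$, because $I$ is determined by $\partial I$. Also
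$\beta\theta\ge L$. So on the event of Proposition~\ref{P:regular},
Lemmas~\ref{L:geom}(3) and \ref{L:Peierls} give
\[
\mu_\Lambda(Q\text{ is bad or }s_Q=-1)\le\sum_{N\ge1}C^Ne^{-\beta\theta N/2}\le1/L .
\]
If $Q$ is good and $s_Q=+1$, then $[\sigma]_Q\cdot e_1\ge1-C/L$ by
Lemma~\ref{L:sign} and \eqref{E:Phi}. Hence, for every block of $\Lambda$,
\begin{equation}\label{E:mag}
\E\big\langle[\sigma]_Q\cdot e_1\big\rangle_\Lambda\ge1-C/L .
\end{equation}
The finite volume pressures are convex in $b$, and by \eqref{E:mag} their slope at
$0$ is at least $1-C/L$. Letting $\Lambda\uparrow\Z^d$ gives
$\Pi(b)-\Pi(0)\ge(1-C/L)b$ for $b>0$. This is the bound on $m^*$.

Uniqueness of the Gibbs measure is a translation invariant event, so it has
probability $0$ or $1$. Suppose the probability is $1$. Then \eqref{E:mag} passes to
the unique measure by bounded convergence. But the symmetry
$(\sigma,h)\mapsto(-\sigma,-h)$ shows that its averaged magnetization is $0$, a
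contradiction.
\end{proof}

\section{Surgery Near a Contour}\label{S:surgery}

\begin{lemma}\label{L:surgery}
Suppose that $\Gamma=(U,I)$ satisfies \eqref{E:R1} and that $\sigma\in\X(\Gamma)$.
There is a configuration $\sigma'$, equal to $\sigma$ outside $\Lambda$ and to
$\tau\sigma$ outside $U$, such that
\[
H_\Lambda(\sigma;h)-H_\Lambda(\sigma';h^I)\ge\theta|U| .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be a core that produces $\Gamma$, and put
$E_j=\sum_{Q\in\Theta^j}\KK_Q(\phi)$.

\emph{Step 1: choice of a layer.} The blocks of $\Theta$ are bad, those of
$U\setminus\Theta$ are good, and $|U|\le(2k_0+1)^d|\Theta|$. Therefore
\begin{equation}\label{E:E0}
E_0\ge cL^{-3d-1}\ell^{d-2}|U|,\qquad E_{k_0}\le CL^{3d}E_0 .
\end{equation}
It follows that some $i\in\{4,7,\dots,k_0-3\}$ satisfies
\begin{equation}\label{E:layer}
E_{i+3}-E_i\le L^{-2}E_i .
\end{equation}
Otherwise we would have $E_{k_0}\ge(1+L^{-2})^{L^3}E_0\ge e^{L/2}E_0$. Let
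$\mathcal L=\Theta^{i+3}\setminus\Theta^i$.

\emph{Step 2: interpolation.} Choose a function $t$ of sites, with values in
$[0,1]$, such that $t=1$ on $\Theta^{i+1}$, $t=0$ outside $\Theta^{i+2}$ and
$|\nabla t|\le1/\ell$. Put
\[
z_x=(1-t_x)\,\tau_x\phi_x+t_x\,\varsigma e_1 .
\]
For $x$ in a block $Q\in\mathcal L$ and $y\sim x$, Lemma~\ref{L:geom} gives
$\tau_y=\tau_x=\varsigma s_Q$. Hence
\[
|\nabla_{xy}z|\le|\nabla_{xy}\phi|+\ell^{-1}|\phi_x-s_Qe_1|,\qquad
|z_x-\varsigma e_1|\le|\phi_x-s_Qe_1| .
\]
By Lemma~\ref{L:sign},
\begin{equation}\label{E:z}
\sum_{x\in Q}\Big(\sum_{y\sim x}|\nabla_{xy}z|^2+\ell^{-2}|z_x-\varsigma e_1|^2\Big)
\le C\KK_Q(\phi),\qquad Q\in\mathcal L .
\end{equation}

\emph{Step 3: projection to the sphere.} For $|\zeta|\le1/4$ let
$\pi_\zeta(z)=T_{-\zeta}^{-1}\big((z-\zeta)/|z-\zeta|\big)$. This map is the
identity on $\bS$, and
\[
|\pi_\zeta(z)-\pi_\zeta(z')|\le C\min\{1,|z-z'|/|z-\zeta|\}.
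\]
In particular $|\pi_\zeta(z)-\varsigma e_1|\le C|z-\varsigma e_1|$. Now let
$|z|,|z'|\le1$ and $|z-z'|=\delta$. Since $n\ge2$, the average of
$|\pi_\zeta(z)-\pi_\zeta(z')|^2$ over the ball $|\zeta|\le1/4$ is at most
\[
C\delta^2\log(e+1/\delta)\le CL\delta^2+\ell^{-3}.
\]
By \eqref{E:z} and \eqref{E:layer} we can therefore fix $\zeta$, different from all
the $z_x$, such that $\phi'_x=\pi_\zeta(z_x)$ satisfies
\begin{equation}\label{E:cost}
\sum_{Q\in\mathcal L}\KK_Q(\phi')\le CL^{-1}E_i+C\ell^{d-3}|U| .
\end{equation}
Also $\phi'=\varsigma e_1$ on $\Theta^{i+1}$, so $\KK_Q(\phi')=0$ for
$Q\in\Theta^i$.

\emph{Step 4: comparison of energies.} Put $\sigma'_x=\Phi_x^{h^I}\phi'_x$. Outside
$\Lambda$ we have $\phi'=e_1$ by Lemma~\ref{L:geom}(2), and
$\Phi^{h^I}=\Phi^h$ because $I\subset\Lambda^\circ$. So $\sigma'=\sigma$ there.
Outside $\Theta^{i+2}$ we have $\phi'=\tau\phi$, and thus $\sigma'=\tau\sigma$ by
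Lemma~\ref{L:geom}(1) and \eqref{E:Phi}. Consequently
$\HH_Q(\sigma';h^I)=\HH_Q(\sigma;h)$ for $Q\notin\Theta^{i+3}$.

On the remaining blocks use the lower bound in \eqref{E:normal} for $(\sigma,h)$ and
the upper bound for $(\sigma',h^I)$. Lemma~\ref{L:identity}, \eqref{E:cost} and
\eqref{E:R1} give
\[
H_\Lambda(\sigma;h)-H_\Lambda(\sigma';h^I)\ge
(c-C/L)E_i-\big(C/\ell+2L^{C_1}\gamma\big)\ell^{d-2}|U| .
\]
By \eqref{E:E0} and \eqref{E:scales}, this is at least $\theta|U|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:Peierls}]
Let $V$ be the set of sites in $U\cap\Lambda$. For a configuration $\xi$ on
$\Lambda\setminus V$, let $E(\xi)$ be the minimum of $H_\Lambda(\sigma';h^I)$ over
all $\sigma'$ that equal $\tau\xi$ on $\Lambda\setminus V$ and obey the boundary
condition. By Lemma~\ref{L:surgery},
\[
Z_\Lambda(h)\,\mu_\Lambda(\X(\Gamma))\le e^{-\beta\theta|U|}\int e^{-\beta E(\xi)}\,d\nu(\xi).
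\]
The Hamiltonian is Lipschitz in the spin at $x$ with constant
$c_x=C+\eps|h_x|\ge1$. Move each spin in $V$ by at most $(\beta c_x)^{-1}$ from the
minimizer. This raises $\beta H_\Lambda$ by at most $|V|$. The allowed cap at $x$ has
measure at least $c(\beta c_x)^{1-n}$, and
$\sum_V\log c_x\le C\ell^d|U|$ by \eqref{E:R1}. Since $\nu$ is even, it follows that
\[
Z_\Lambda(h^I)\ge e^{-C\ell^d|U|\log\beta}\int e^{-\beta E(\xi)}\,d\nu(\xi).
\]
Combining the last two displays with \eqref{E:R2}, we obtain
\[
\mu_\Lambda(\X(\Gamma))\le
\exp\Big(-|U|\big(\beta\theta-\beta L^{C_1}\gamma\ell^{d-2}-C\ell^d\log\beta\big)\Big).
\]
Since $\beta\ge\ell^2L^a$, we have $\ell^2\log\beta\le5\beta L^{1-a}$. For $a$ large,
both subtracted terms are at most $\beta\theta/4$.
\end{proof}

\section{Energetic Estimates}\label{S:energy}

\begin{proof}[Proof of Lemma~\ref{L:identity}]
Fix an edge $\langle xy\rangle$ and write $s=\nabla_{xy}\sigma$ and $B=B_{xy}$. We
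have $s-B=A_{xy}-(\sigma_x\cdot B)\sigma_x$ and
$\sigma_x\cdot A_{xy}=\sigma_x\cdot s=-\frac12|s|^2$. Hence
\[
|s-B|^2=|A_{xy}|^2+(\sigma_x\cdot B)^2+(\sigma_x\cdot B)|s|^2 .
\]
Exchanging $x$ and $y$ gives
\[
|s-B|^2=|A_{yx}|^2+(\sigma_y\cdot B)^2-(\sigma_y\cdot B)|s|^2 .
\]
Adding these, we find that $\frac12|s|^2-s\cdot B$ is the sum over the two
orientations of the edge of
\[
\tfrac14\Big(|A_{xy}|^2-\tfrac12(s\cdot B)|s|^2+(\sigma_x\cdot B)^2-|B|^2\Big).
\]
Summed over $y\sim x$, the last two terms give
$\sigma_x\cdot\mathsf M_x\sigma_x=\sigma_x\cdot(\chi\Sigma+\sN_x)\sigma_x-\chi\tr\Sigma$.
So the right side in the lemma is the difference, between $(\sigma,h)$ and
$(\sigma',h')$, of the formal sum
\[
\sum_e\big(\tfrac12|\nabla_e\sigma|^2-\nabla_e\sigma\cdot\nabla_eg\big)
+\sum_x\big(\sigma_x\cdot\sD\sigma_x-r_x\cdot\sigma_x\big).
\]
Both $\sigma-\sigma'$ and $g-g'$ have finite support. We may therefore sum by parts
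in the difference, and \eqref{E:Poisson} concludes the proof.
\end{proof}

We turn to Proposition~\ref{P:normal}. Fix a block $Q$, and let $Q^+$ consist of its
sites and their neighbours. Define
\[
\FF_e=\sum_{q\subsetneq Q}[\sN]_q\,\mathsf u^q_e,\qquad
Y^i_x=\FF_e\otimes\nabla_eg\quad\text{for }e=\langle x,x+\hat e_i\rangle,\ x\in Q .
\]
Call $Q$ \emph{clean} if the following bounds hold for all $k\le J$, all sites and
edges of $Q^+$, all $i$, and all dyadic cubes $q\subset Q$, where $R$ is the side of
$q$:
\begin{gather}
|g_{k,x}|\le L^{C_0}\eps2^{k/2},\qquad|\nabla_eg_k|\le L^{C_0}\eps2^{-k/2},\qquad
|r_x|\le L^{C_0}\gamma\ell^{-2},\label{E:c1}\\
|[\sN]_q|\le L^{C_0}\eps^2R^{-1},\qquad|[Y^i]_q|\le L^{C_0}\eps^3R^{-1/2}.\label{E:c2}
\end{gather}
Otherwise $Q$ is \emph{dirty}. The next lemma is proved in Section~\ref{S:random}.

\begin{lemma}\label{L:clean}
For a suitable $C_0$, we have $\bP(Q\text{ is dirty})\le\eps^{-C}e^{-L^2}$. Moreover,
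$|r_x|$ and $|B_{xy}|$ have $L^{8d+4}(\bP)$ norm at most $1$.
\end{lemma}

We first show that $\Phi$ absorbs the fast motion.

\begin{lemma}\label{L:frame}
Let $Q$ be clean, $x\in Q$ and $u\in\bS$. Then
\begin{align}
|\Phi_yu-\Phi_xu|&\le L^C\eps|x-y|^{1/2}&&(y\in Q),\label{E:holder}\\
|\Phi_yu-\Phi_xu-P_{\Phi_xu}B_{xy}|&\le L^C\eps^2&&(y\sim x).\label{E:frame}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{E:c1}, $\sum_k|g_k|\le L^C\gamma\le\sqrt\gamma$ on $Q^+$. So $\Phi$ is given
there by the composition. Put $u_{J+1}=u'_{J+1}=u$, and
\[
u_k=T_{g_{k,x}}u_{k+1},\quad u_k'=T_{g_{k,y}}u'_{k+1},\quad
z_k=u'_k-u_k,\quad b_k=g_{k,y}-g_{k,x}.
\]
Then $|z_k|\le(1+C|g_{k,x}|)|z_{k+1}|+C|b_k|$, and so
$|z_k|\le C\sum_{j\ge k}|b_j|$. For $y\in Q$,
\[
|b_j|\le L^C\eps\min\{2^{j/2},|x-y|2^{-j/2}\}\le L^C\eps|x-y|^{1/2}.
\]
This proves \eqref{E:holder}.

Now let $y\sim x$. Then $|b_k|+|z_{k+1}|\le L^C\eps2^{-k/2}$. The derivative of
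$z\mapsto z/|z|$ at $u_{k+1}+g_{k,x}$ is $P_{u_{k+1}}+O(L^C\eps2^{k/2})$. Taylor's
formula therefore gives
\[
z_k=P_{u_{k+1}}(z_{k+1}+b_k)+O(L^C\eps^2).
\]
We have $u_{k+1}\cdot z_{k+1}=-\frac12|z_{k+1}|^2$ and
$|u_{k+1}-u_0|\le C\sum_{j\le k}|g_{j,x}|\le L^C\eps2^{k/2}$. Hence
\[
z_k=z_{k+1}+P_{u_0}b_k+O(L^C\eps^2).
\]
Summing over the $J+1\le CL$ values of $k$ proves \eqref{E:frame}.
\end{proof}

Apply \eqref{E:frame} with $u=\phi_x$. It gives
$A_{xy}=\Phi_y\phi_y-\Phi_y\phi_x+O(L^C\eps^2)$. By \eqref{E:Phi}, for $x$ in a clean
block and $y\sim x$,
\begin{equation}\label{E:A}
\tfrac12|\nabla_{xy}\phi|-L^C\eps^2\le|A_{xy}|\le2|\nabla_{xy}\phi|+L^C\eps^2,
\qquad|B_{xy}|\le L^C\eps,\qquad|A_{xy}|\le3 .
\end{equation}

\begin{lemma}\label{L:fluct}
If $Q$ is clean, then for every $\sigma$
\[
\Big|\sum_{x\in Q}\sigma_x\cdot\sN_x\sigma_x\Big|\le
L^C\gamma^2\big(\KK_Q(\phi)+\ell^{d-2}\big).
\]
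\end{lemma}

\begin{proof}
We treat one matrix entry at a time, and keep the names $\sN$ and $\FF$ for that
entry. Let $f(u)$ be the corresponding entry of $uu^T$, and put
$S=\sum_{e\subset Q}|\nabla_e\phi|$. By \eqref{E:Haar} and \eqref{E:paths},
\[
\sum_{x\in Q}\sN_xf(\sigma_x)=|Q|\,[\sN]_Q[f(\sigma)]_Q+\sum_{e\subset Q}\FF_e\nabla_ef(\sigma).
\]
By \eqref{E:c2}, the first term is $O(L^C\eps^2\ell^{d-1})$. At most $2^d$ cubes of
each side contribute to a given $\FF_e$, so \eqref{E:c2} also gives
$|\FF_e|\le L^C\eps^2$.

Let $\mathsf p(u)=P_u\,\mathrm{grad}f(u)$. For $e=\langle x,y\rangle$ we have
$\nabla_e\sigma=P_{\sigma_x}B_{xy}+A_{xy}$. Thus, by \eqref{E:A},
\[
\nabla_ef(\sigma)=\mathsf p(\sigma_x)\cdot B_{xy}+O(|A_{xy}|+|B_{xy}|^2)
=\mathsf p(\sigma_x)\cdot B_{xy}+O(|\nabla_e\phi|+L^C\eps^2).
\]
The error contributes at most $L^C(\eps^2S+\eps^4\ell^d)$. What remains is a bounded
number of sums $\sum_QY_xp(\sigma_x)$, where $Y$ is an entry of some $Y^i$ and $p$ is
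a component of $\mathsf p$.

Let $x,y\in\hat q$, with $q$ of side $R$. Then \eqref{E:Phi} and \eqref{E:holder} give
$|\sigma_x-\sigma_y|\le2|\phi_x-\phi_y|+L^C\eps R^{1/2}$. By the first bound in
\eqref{E:paths},
\[
\sum_{q\subset Q\text{ of side }R}|q|\,\big|[p(\sigma)]_q-[p(\sigma)]_{\hat q}\big|
\le CRS+L^C\eps R^{1/2}\ell^d .
\]
Now apply \eqref{E:Haar} with $F=Y$, use \eqref{E:c2}, and sum over the $J$ values of
$R$. This yields
\[
\Big|\sum_{x\in Q}Y_xp(\sigma_x)\Big|\le
L^C\big(\eps^3\ell^{d-1/2}+\eps^3\ell^{1/2}S+\eps^4\ell^d\big).
\]
Since $\eps^2=\gamma^2/\ell$, each of the terms we have collected is at most
$L^C\gamma^2(\ell^{d-2}+S/\ell)$. Finally,
$S/\ell\le C(\KK_Q(\phi)+\ell^{d-2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:normal}]
Let $Q$ be clean. We go through the terms of \eqref{E:dens}. By \eqref{E:A},
\[
\tfrac18|\nabla_{xy}\phi|^2-L^C\eps^4\le|A_{xy}|^2\le8|\nabla_{xy}\phi|^2+L^C\eps^4,
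\]
and $\eps^4=\gamma^4\ell^{-2}$. The next term is bounded by
\[
|B_{xy}||\nabla_{xy}\sigma|^3\le C|B_{xy}|\big(|A_{xy}|^3+|B_{xy}|^3\big)
\le L^C\eps|A_{xy}|^2+L^C\eps^4 .
\]
By \eqref{E:chi}, $\sD+\chi\Sigma=\sW+O(\gamma^2\ell^{-2})$. The quantity
$\sigma_x\cdot\sW\sigma_x$ lies between $\frac14\ell^{-2}|P_{e_1}\sigma_x|^2$ and
$K\ell^{-2}|P_{e_1}\sigma_x|^2$. By \eqref{E:Phi}, each of $|P_{e_1}\sigma_x|^2$ and
$|P_{e_1}\phi_x|^2$ is at most twice the other plus $C\gamma$. The term containing
$\sN$ is bounded by Lemma~\ref{L:fluct}, and the one containing $r$ by \eqref{E:c1}.
Together these estimates give \eqref{E:normal} with $X_Q=L^C\gamma$.

For any block we have $|\mathfrak h_x|\le C(1+|r_x|+\sum_{y\sim x}|B_{xy}|^2)$ and
$\KK_Q\le C\ell^d$. So \eqref{E:normal} always holds with
\[
X_Q=L^C\gamma+C\,\mathbf 1_{\{Q\text{ dirty}\}}\,\ell^{2-d}
\sum_{x\in Q}\Big(1+|r_x|+\sum_{y\sim x}|B_{xy}|^2\Big).
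\]
This variable has the required locality. By Lemma~\ref{L:clean} and the
Cauchy--Schwarz inequality, the second term has $L^{2d+1}(\bP)$ norm at most
$\eps^{-C}e^{-cL^2}\le\gamma$.
\end{proof}

\section{Probabilistic Estimates}\label{S:random}

\subsection{Polynomials in the Field}
For a random variable $F$, write $F\prec t$ if $\|F\|_p\le(pL)^Ct$ for all $p\ge2$.
This relation is preserved by products and by sums, and factors of $J$ can be
ignored. By \eqref{E:law}, $h_x\prec1$. Markov's inequality with $p=L^2$ shows that
$F\prec t$ implies
\begin{equation}\label{E:tail}
\bP(|F|>L^Ct)\le e^{-L^2}.
\end{equation}
Let $\partial_zF$ be the difference between $F$ and its value when $h_z$ is
resampled. Reveal the $h_z$ one at a time. The increments of the resulting martingale
are conditional expectations of the $\partial_zF$. So the inequalities of Burkholder
and Minkowski give
\begin{equation}\label{E:Burk}
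\|F-\E F\|_p\le Cp\Big(\sum_z\|\partial_zF\|_p^2\Big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{L:clean}]
By \eqref{E:kernels} and \eqref{E:Burk},
\[
g_{k,x}\prec\eps2^{k/2},\qquad\nabla_eg_k\prec\eps2^{-k/2},\qquad
r_x\prec\eps\ell^{-3/2}=\gamma\ell^{-2}.
\]
This gives the last assertion. There are at most $\eps^{-C}$ conditions in
\eqref{E:c1} and \eqref{E:c2}. By \eqref{E:tail}, it remains to prove that
$[\sN]_q\prec\eps^2/R$ and $[Y^i]_q\prec\eps^3R^{-1/2}$.

For any cube $q$ of side $R$ let $\omega_q(z)=(R+\dist(z,q))^{1-d}$. Then
\begin{equation}\label{E:omega}
c\,\omega_q(z)\le\frac1{|q|}\sum_{x\in q}\langle x-z\rangle^{1-d}\le C\omega_q(z),
\qquad\sum_z\omega_q(z)^2\le CR^{2-d}\le C/R .
\end{equation}
Below, $B_x$ and $B'_x$ denote components of $B_{x,x\pm\hat e_i}$. By
\eqref{E:kernels}, each has the form $\eps\sum_z\mathsf k(x-z)h^j_z$, where $h^j$ is a
component of $h$ and $|\mathsf k(x)|\le C\langle x\rangle^{1-d}$.

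\emph{Linear terms.} For deterministic weights $|\alpha_x|\le1$ and any cube $q$,
\eqref{E:omega} and \eqref{E:Burk} give
\begin{equation}\label{E:lin}
\partial_z[\alpha B]_q\prec\eps\,\omega_q(z),\qquad[\alpha B]_q\prec\eps R^{-1/2}.
\end{equation}

\emph{Quadratic terms.} We claim that
\begin{equation}\label{E:claim}
[\mathsf k(\cdot-z)B']_q\prec\eps R^{-1/2}\omega_q(z).
\end{equation}
If $\dist(z,q)\ge R$, then $|\mathsf k(x-z)|\le C\omega_q(z)$ on $q$, and
\eqref{E:lin} applies. Otherwise split $q$ into the shells
$s\le\langle x-z\rangle<2s$, with $s\le CR$ dyadic. Apply \eqref{E:lin} in a cube of
side $4s$ containing the shell. Its contribution is
$\prec R^{-d}s^d\,s^{1-d}\,\eps s^{-1/2}=\eps R^{-d}s^{1/2}$. Summing over $s$ proves
\eqref{E:claim}.

The entries of $\sN_x$ are linear combinations of the variables
$B_xB'_x-\E B_xB'_x$. The product rule writes $\partial_z[BB']_q$ as a sum of two
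terms of the form $\eps(\partial_zh_z^j)[\mathsf k(\cdot-z)B']_q$. In one of them the
field in the average is the resampled one, which has the same law. Hence
\begin{equation}\label{E:quad}
\partial_z[\sN]_q\prec\eps^2R^{-1/2}\omega_q(z),\qquad[\sN]_q\prec\eps^2/R ,
\end{equation}
where the second bound follows from \eqref{E:Burk} and \eqref{E:omega}.

\emph{Cubic terms.} An entry of $Y^i_x$ has the form
$\sum_{q'}[\sN]_{q'}\mathsf u^{q'}_xB_x$. Here $\mathsf u^{q'}_x$ is the coefficient of
the edge $\langle x,x+\hat e_i\rangle$, which vanishes unless $x\in\hat q'$. It is
enough to bound the contribution to $[Y^i]_q$ of the cubes $q'$ of one side $R'$.

If $2R'\ge R$, at most $2^d$ cubes contribute. By \eqref{E:lin} and \eqref{E:quad},
each gives a term $\prec(\eps^2/R')\cdot R'\eps R^{-1/2}=\eps^3R^{-1/2}$.

If $2R'<R$, the contribution is the average over $q'\subset q$ of
\[
V_{q'}=[\sN]_{q'}Z_{q'},\qquad Z_{q'}=|q'|^{-1}\sum_{x\in\hat q'}\mathsf u^{q'}_xB_x .
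\]
By \eqref{E:lin}, $Z_{q'}\prec\eps\sqrt{R'}$ and
$\partial_zZ_{q'}\prec\eps R'\omega_{q'}(z)$. With \eqref{E:quad} this gives
$\partial_zV_{q'}\prec\eps^3\omega_{q'}(z)$. By \eqref{E:omega}, the average of
$\omega_{q'}(z)$ over $q'\subset q$ is at most $C\omega_q(z)$. Finally, $V_{q'}$ is odd
in $h$, so it has mean zero. Thus \eqref{E:Burk} bounds the contribution by
$\eps^3R^{-1/2}$.
\end{proof}

\subsection{Estimates Uniform Over Contours}

\begin{proof}[Proof of Lemma~\ref{L:count}]
Go from the origin to the anchored set, and then around a spanning tree of it. This
path has at most $(d+2)N$ steps. List the $s$ blocks in the order of their first
visits. Their successive differences, starting from the origin, form a vector in
$\Z^{ds}$ of $\ell^1$ norm at most $(d+2)N$. The number of such vectors is at most
$2^{ds}\binom{(d+2)N+ds}{ds}\le(CN/s)^{ds}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:regular}]
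\emph{Condition \eqref{E:R1}.} Let $\bar X=L^C\gamma$ bound the $L^{2d+1}(\bP)$ norms
of the $X^*_Q$. For $i\ge0$, call $Q$ \emph{$i$-marked} if $X_Q^*>2^iL\bar X$. This has
probability at most $(2^iL)^{-2d-1}$. Within each residue class of blocks modulo $3$,
the $X_Q^*$ are independent.

Fix $i$ and a class. By Lemma~\ref{L:count}, the probability that some anchored $U$
contains at least $4^{-i}|U|$ $i$-marked blocks of that class is at most
\[
\sum_{s\ge1}\big((C4^i)^d(2^iL)^{-2d-1}\big)^s\le C2^{-i}/L .
\]
Sum over $i$ and over the classes. With probability at least $1-C/L$, every anchored
$U$ then satisfies
\[
\sum_{Q\in U}X_Q^*\le L\bar X|U|\Big(1+3^d\sum_{i\ge0}2^{i+1}4^{-i}\Big)\le L^C\gamma|U| .
\]

\emph{Condition \eqref{E:R2}.} For a finite set $I$ of blocks, put
$F_I=\beta^{-1}\log Z_\Lambda(h^{I\cap\Lambda^\circ})$. Given $I$ and $I'$, condition on
the field outside $(I\triangle I')\cap\Lambda^\circ$. This fixes the boundary
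condition. By the symmetry in \eqref{E:law}, $F_I$ and $F_{I'}$ have the same
conditional law. Each is $\eps$-Lipschitz in every remaining $h_x$. So its martingale
increments are bounded by $\eps(|h_x|+\E|h_x|)$, and are conditionally sub-Gaussian
with variance parameter $C\eps^2$. Hence
\begin{equation}\label{E:conc}
\bP(|F_I-F_{I'}|>t)\le4\exp\Big(-\frac{ct^2}{\eps^2\ell^d|I\triangle I'|}\Big).
\end{equation}

Consider contours with $U$ anchored and $|U|=N$, so that $|\partial I|\le dN$. Tile the
lattice of blocks by dyadic cubes of side $2^j$. Let $I_j$ be the union of those cubes
that are at least half filled by $I$; thus $I_0=I$. In a box $S$ with sides comparable
to $2^j$, the $\ell^1$ Poincar\'e inequality says that
$\min\{|S\cap I|,|S\setminus I|\}$ is at most $C2^j$ times the number of edges of
$\partial I$ inside $S$. We use it twice.

Applied to single cubes, it gives $|I\triangle I_j|\le C2^jN$, and hence
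$|I_j\triangle I_{j+1}|\le C2^jN$.

Next take two adjacent cubes of which exactly one lies in $I_j$. The density of $I$ in
their union is between $1/4$ and $3/4$, so the union contains at least $c2^{j(d-1)}$
edges of $\partial I$. Therefore $I_j$ has at most $s_j=CN2^{-j(d-1)}$ boundary faces.
In particular $I_j=\varnothing$ when $s_j<1$.

Each such pair of cubes contains a block of $U$. So $I_j$ is determined by at most
$\min\{s_j,N\}$ blocks of $U$ together with, for each of them, a set of faces of its
cube. By Lemma~\ref{L:count}, and since $d\ge3$, the pair $(I_j,I_{j+1})$ takes at most
$\exp(C(j+1)N4^{-j})$ values.

Now apply \eqref{E:conc} with $t_j=L\eps\ell^{d/2}N2^{-j/4}$, for those $j$ with
$s_j\ge1$. For these $j$ we have $2^j\le C\sqrt N$. The probability that
$|F_{I_j}-F_{I_{j+1}}|>t_j$ for some possible pair is at most
\[
4\exp\big(C(j+1)N4^{-j}-cL^2N2^{-3j/2}\big)\le4\exp(-cL^2N^{1/4}).
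\]
The sum of these bounds over $j$ and $N$ is at most $1/L$. Outside the exceptional
event,
\[
|F_I-F_\varnothing|\le\sum_jt_j\le CL\eps\ell^{d/2}|U|\le CL\gamma\ell^{d-2}|U| ,
\]
where the last step uses $d\ge3$ again.
\end{proof}

\section{Below the Threshold}\label{S:below}

In this section $d=3$ and the field is Gaussian. We choose coordinates in which
$\Sigma=\mathrm{diag}(\lambda_1,\dots,\lambda_n)$ and $v=e_1$, and we compute pressures
on tori $\mathbb T$ of even side. Let $\Pi_0$ be the pressure obtained by setting
$\sD=0$ and replacing $\lambda_2$ by $\lambda_1$. The first lemma adapts the argument
of \cite{AW,DHP}, keeping track of $\eps$.

\begin{lemma}\label{L:iso}
For $0<b\le1$, we have $\Pi_0'(b-)\le C(b/\eps^4)^{1/8}$.
\end{lemma}

\begin{proof}
Work on a large torus, and let $m=\E\langle\sigma_0\cdot e_1\rangle\in[0,1]$ be the
derivative of its pressure at $b$. By convexity it suffices to bound $m$. Let $Q$ be a
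cube of side $R=\lceil b^{-1/2}\rceil$. Add a field $te_1$ in $Q$, call the resulting
Hamiltonian $H_t$, and let $F(t)=\beta^{-1}\E\log Z$.

Choose angles $\vartheta_x$ equal to $\pi$ on $Q$, supported in a cube of side $3R$,
and satisfying $|\nabla\vartheta|\le\pi/R$. Let $\mathcal R_\pm$ rotate the
$(e_1,e_2)$-plane at each site $x$ by $\pm\vartheta_x$. Then
\[
H_{-t}(\mathcal R_\pm\sigma;\mathcal R_\pm h)=H_t(\sigma;h)+\mathcal E_\pm(\sigma),
\]
where $\mathcal E_\pm$ is the change in the exchange term and in the uniform field
term. In the sum of the two, the terms that are odd in $\nabla\vartheta$ cancel. Thus
\[
\mathcal E_++\mathcal E_-\le\sum_e|\nabla_e\vartheta|^2+CbR^3\le CR .
\]
The rotations preserve $\nu$ and the law of $h$. Jensen's inequality, averaged over
the two signs, gives $F(t)-F(-t)\le CR$.

The extra field amounts to a shift of the Gaussian vector $h|_Q$. This changes its law
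by at most $|t|R^{3/2}/\eps$ in total variation. Hence
$F'(-t)\ge R^3(m-2tR^{3/2}/\eps)$ for $t\ge0$. Take $t=m\eps R^{-3/2}/4$. By convexity,
\[
\tfrac14m^2\eps R^{3/2}\le2tF'(-t)\le F(t)-F(-t)\le CR .
\]
So $m^2\le Cb^{1/4}/\eps$.
\end{proof}

\begin{lemma}\label{L:compare}
For all $b$, we have $|\Pi(b)-\Pi_0(b)|\le\|\sD\|+C\eps^2(\lambda_2-\lambda_1)$.
\end{lemma}

\begin{proof}
Removing $\sD$ changes the pressure by at most $\|\sD\|$, so let $\sD=0$. Fix $b$. Let
$\varpi(t)$ be the pressure when the second component of $h$ has standard deviation
$|t|$. This function is convex and even. Let $\varpi_*$ be the pressure at $\eps=0$.
Jensen's inequality gives $\varpi(t)\ge\varpi_*$.

For an upper bound we use Gaussian domination \cite{FSS}. For any finite measure $\nu'$
on $\bS$ and any $u:\mathbb T\to\R^n$, it states that
\[
\int e^{-\frac\beta2\sum_e|\nabla_e\sigma-\nabla_eu|^2}\prod_xd\nu'(\sigma_x)
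\le\int e^{-\frac\beta2\sum_e|\nabla_e\sigma|^2}\prod_xd\nu'(\sigma_x).
\]
Take $d\nu'=e^{\beta b\,e_1\cdot\sigma}d\nu$ and $-\Delta u=\eps(h-[h]_{\mathbb T})$. This
gives
\[
\beta^{-1}\log Z(h)\le\beta^{-1}\log Z(0)+\tfrac12\sum_e|\nabla_eu|^2
+\eps|\mathbb T|\,|[h]_{\mathbb T}| .
\]
Taking expectations and letting the torus grow, we obtain
$\varpi(t)\le\varpi_*+\frac12G(0)\eps^2(t^2+nK)$. With $t_i=\sqrt{\lambda_i}\ge1$,
convexity now yields
\[
0\le\varpi(t_2)-\varpi(t_1)\le(t_2-t_1)\big(\varpi(t_2+1)-\varpi(t_2)\big)
\le C\eps^2(\lambda_2-\lambda_1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:small}]
Let $\xi=(\|\sD\|+\eps^2(\lambda_2-\lambda_1))/\eps^4$. We may assume $\xi\le1$. By
convexity and the two lemmas, for $0<b\le1$,
\[
m^*(v)\le\frac{\Pi(b)-\Pi(0)}b\le C(b/\eps^4)^{1/8}+C\xi\eps^4/b .
\]
Take $b=\eps^4\xi^{8/9}$, or let $b\downarrow0$ if $\xi=0$.
\end{proof}

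\begin{proof}[Proof of Corollary~\ref{C:main}]
Statements (1)--(3) are special cases of the two theorems, after enlarging $a$. The
second half of (4) follows from Lemma~\ref{L:iso}, since $\Pi'(b+)\le\Pi'(2b-)$.

For the first half, let $a$ be as in Theorem~\ref{T:order} and put $\kappa=\eps^4L^a$.
Let $\tilde\Pi$ and $\tilde m^*$ refer to the model with $\sD=-\kappa vv^T$. Then
$0\le\tilde\Pi-\Pi\le\kappa$, so
\[
\Pi'(b+)\ge\frac{\Pi(b)-\Pi(0)}b\ge\tilde m^*(v)-\frac\kappa b .
\]
By Theorem~\ref{T:order}, this tends to $1$ when $b\ge\eps^4L^{a+1}$.
\end{proof}

\end{document}
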